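\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bl}{{\mathbf l}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\tilde w}

\title[Anomalous dissipation with fast rotation]{Anomalous dissipation for unforced Navier--Stokes equations with fast rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rotating Navier--Stokes equations without external force,
\[
u_t+(u\cdot\nabla)u+\Omega\,e_3\times u+\nabla\pi=\nu\Delta u,\qquad \operatorname{div}u=0,\eqno{(*)}
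\]
on a rectangular three-dimensional torus. It is known that on almost every torus fast rotation suppresses anomalous dissipation: for smooth data, the energy dissipated in a fixed time vanishes if $|\Omega|\to\infty$ and then $\nu\to0$. We prove that this fails on a dense set of tori. On each of them there are a smooth initial datum and numbers $T,c>0$, all independent of $\nu$ and $\Omega$, such that
\[
\nu\int_0^T\|\nabla u\|_{L^2}^2\,dt\ge c
\]
for every small $\nu$ and all $|\Omega|\ge\Omega_0(\nu)$. A fixed amount of energy is lost at the Kolmogorov wave numbers $|k|\sim\nu^{-3/4}$. The proof uses resonant averaging and an infinite chain of triads which solves the effective equation exactly.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\it Equations.\/}
Let $\T=\prod_{i=1}^3\R/(2\pi L_i\Z)$, with the normalized Lebesgue measure. Our object is the Cauchy problem
\begin{equation}\label{NS}
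u_t+(u\cdot\nabla)u+\Omega\,e_3\times u+\nabla\pi=\nu\Delta u,\qquad
\operatorname{div}u=0,\qquad u(0)=u_0
\end{equation}
on $\T$, where $\nu>0$ and $\Omega\in\R$. We write $H^s$ for the Sobolev space of real divergence-free vector fields with zero mean, with the norm $\|u\|_s=\|(-\Delta)^{s/2}u\|_{L^2}$. A smooth $u_0$ defines a unique smooth solution, which exists as long as its $H^3$-norm stays bounded. The Coriolis force does no work, so
\[
\|u(T)\|_0^2+2\cD(\nu,\Omega)=\|u_0\|_0^2,\qquad
\cD(\nu,\Omega)=\nu\int_0^T\|u(t)\|_1^2\,dt .
\]
The dissipation is called \emph{anomalous} if $\cD$ stays away from zero as $\nu\to0$. This is a basic postulate of Kolmogorov's theory of turbulence, which also places the loss of energy at the wave numbers $|k|\sim\nu^{-3/4}$.

Fast rotation is expected to destroy the anomaly. The theory of weak inertial-wave turbulence predicts an energy flux which vanishes with $|\Omega|^{-1}$, see \cite{Galtier}. For flows driven by a vertically invariant horizontal force, Gallet \cite{Gallet} proved two-dimensionalization, and hence absence of the anomaly, when $|\Omega|$ exceeds a threshold depending on $\nu$. This leads to the following question.
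\medskip

\noindent{\bf Problem.} {\it Is it true that on every torus, for every smooth $u_0$ and every $T>0$,
\begin{equation}\label{problem}
\lim_{\nu\to0}\ \limsup_{|\Omega|\to\infty}\cD(\nu,\Omega)=0\,?
\end{equation}}

\noindent{\it Effective equation.\/}
A \emph{mode} is a pair $\bk=(k,\mu_\bk)$, where $k\ne0$ belongs to the lattice $\prod L_i^{-1}\Z$ and $\mu_\bk=\pm|k|$. The conjugate mode is $\bar\bk=(-k,\mu_\bk)$. Choose unit vectors $h_\bk\in\mathbb C^3$ such that
\[
ik\times h_\bk=\mu_\bk h_\bk,\qquad h_{\bar\bk}=\bar h_\bk .
\]
For each pair of conjugate modes one phase is free. The fields $e_\bk=h_\bk e^{ik\cdot x}$ are eigenfields of the curl and form an orthonormal basis of the complexified space $H^0$. We write $w=\sum w_\bk e_\bk$; real fields have $w_{\bar\bk}=\bar w_\bk$.

Let $\mathbf P$ be the Leray projection. Then $-\mathbf P(e_3\times e_\bk)=i\omega_\bk e_\bk$, where
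\[
\omega_\bk=k_3/\mu_\bk .
\]
The operators $\Phi_\theta e_\bk=e^{i\omega_\bk\theta}e_\bk$ are isometries of every $H^s$. In the interaction representation $w(t)=\Phi_{-\Omega t}u(t)$, Eq.~\eqref{NS} becomes
\begin{equation}\label{inter}
\dot w=\nu\Delta w+Y(w,\Omega t),\qquad
Y(w,\theta)=-\Phi_{-\theta}\mathbf P\big((\Phi_\theta w\cdot\nabla)\Phi_\theta w\big).
\end{equation}
Since $-\mathbf P((u\cdot\nabla)u)=\mathbf P(u\times\operatorname{curl}u)$, we have
\begin{equation}\label{Y}
Y_\bm(w,\theta)=\frac12\sum_{k+l=m}e^{i\theta(\omega_\bk+\omega_\bl-\omega_\bm)}(\mu_\bl-\mu_\bk)\Gamma_{\bk\bl\bm}\,w_\bk w_\bl,
\end{equation}
where $\Gamma_{\bk\bl\bm}=\det(h_\bk,h_\bl,\bar h_\bm)$. Let $R_\bm(w)$ be the part of this sum in which $\omega_\bk+\omega_\bl=\omega_\bm$. The \emph{effective equation} is
\begin{equation}\label{eff}
\dot\tw=\nu\Delta\tw+R(\tw).
\end{equation}
The dissipation $\cD$ depends only on the actions $|w_\bk|^2$, so its limit as $|\Omega|\to\infty$ can be read from \eqref{eff}.
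\medskip

\noindent{\it Results.\/}
The answer to the Problem is negative.

\begin{theorem}\label{main}
There is a dense set of triples $(L_1,L_2,L_3)\in(0,\infty)^3$ for which the following holds. There exist a $C^\infty$-smooth field $u_0\in H^0$ and positive numbers $T,\nu_0,c,C$ such that for every $\nu\in(0,\nu_0]$ and every $\Omega$ with $|\Omega|\ge\Omega_0(\nu)$ the solution of \eqref{NS} is smooth on $[0,T]$ and
\begin{equation}\label{anomaly}
\nu\int_0^T\|\Pi_\nu u(t)\|_1^2\,dt\ge c .
\end{equation}
Here $\Pi_\nu$ is the projection to the wave numbers $C^{-1}\nu^{-3/4}\le|k|\le C\nu^{-3/4}$. In particular,
\[
\liminf_{\nu\to0}\ \liminf_{|\Omega|\to\infty}\cD(\nu,\Omega)>0 .
\]
\end{theorem}

A restriction on the torus cannot be avoided. Babin, Mahalov and Nicolaenko \cite{BMN1,BMN2} showed that for almost all periods there are no resonances between three non-zero frequencies. Then \eqref{eff} splits into a two-dimensional flow and a linear equation whose Sobolev norms do not grow (see also \cite{KY}), and \eqref{problem} holds.

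The reduction to \eqref{eff} follows Huang, Kuksin and Maiocchi \cite{HKM}. They pass to the interaction representation, average on short time intervals without any assumption on the linear spectrum, and recover the actions from an effective equation. This freedom matters here, since the frequencies $\omega_\bk$ are dense in $[-1,1]$ and our periods are dictated by the nonlinearity. For \eqref{NS} the averaging theorem itself is known \cite{Sch,BMN2}; a short proof in the manner of \cite{HKM} is included in Section~\ref{s-av}.

The new part is in Sections \ref{s-eff} and \ref{s-diss}. We find an infinite self-similar chain of resonant triads, with wave numbers of order $2^j$, which is invariant for \eqref{eff}. Each link contains two triads, and the ratio of their coupling constants depends on the periods. We choose the periods so that this ratio is $2^{1/3}$, in agreement with Kolmogorov's scaling. The inviscid chain has a linear first integral. Viscosity is forced to absorb a part of it, and for this value of the ratio the absorption costs an amount of energy which is independent of $\nu$.

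The closest earlier results concern resonant domains. For every torus and fixed $\nu$, global regularity at large $|\Omega|$ was proved in \cite{BMN2}. The bounds obtained there deteriorate as $\nu\to0$; on rational tori Kishimoto and Yoneda \cite{KY} made them polynomial in $\nu^{-1}$. Theorem~\ref{main} shows that $\int_0^T\|u\|_1^2dt$ can have the largest order, $\nu^{-1}$, allowed by the energy identity. Golse, Mahalov and Nicolaenko \cite{GMN} used one or two resonant triads in a cylinder to obtain large but finite bursts of enstrophy. They also recall the question whether shell models describe actual fluid flows asymptotically. The formulas for a single triad, which we use, go back to Waleffe \cite{Wal}.

Without rotation, the examples of anomalous dissipation for the Navier--Stokes equations known to us use a force which depends on $\nu$ and is not uniformly smooth \cite{BD,Ch}, or initial data which become rough as $\nu\to0$ \cite{JY}. The anomaly is also known for the forced dyadic model \cite{CF}, which is not derived from the fluid equations. Recent works \cite{OA,Zh,ABC} construct singularities of the Euler equations, but a singularity by itself gives no lower bound on $\cD$. We know of no earlier example with one smooth initial datum and no force.
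\medskip

\noindent{\it Generalizations and limitations.\/}
The proof applies to a family of data \eqref{data} which come arbitrarily close, in $C^\infty$, to a plane wave with wave vectors $\pm k$. The numbers $T,c,C$ then depend on the datum.

The rotation in Theorem~\ref{main} must grow as $\nu\to0$, and we do not estimate $\Omega_0(\nu)$. Thus the theorem does not settle the classical problem of anomalous dissipation at fixed $\Omega$, in particular at $\Omega=0$. We also do not know whether \eqref{problem} holds on the cubic torus.

\section{Resonant averaging in Sobolev spaces}\label{s-av}

In this section the torus is arbitrary and $\nu>0$ is fixed. Since $\Phi_\theta$ is an isometry, the maps $Y(\cdot,\theta):H^3\to H^0$ are bounded and Lipschitz on balls, uniformly in $\theta$.

\begin{lemma}\label{l-av}
The map $R:H^3\to H^0$ is bounded and Lipschitz on balls. For each $M$ there is a function $\varkappa$, tending to zero at infinity, such that
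\[
\Big\|\frac1\Theta\int_{\theta_0}^{\theta_0+\Theta}Y(v,\theta)\,d\theta-R(v)\Big\|_0\le\varkappa(|\Theta|)
\qquad\text{if }\ \|v\|_4\le M,\ \ \theta_0\in\R .
\]
\end{lemma}

\begin{proof}
Let $v^n$ be the truncation of $v$ to $|k|\le n$. For $v^n$ the sums \eqref{Y} are finite. The resonant terms give $R(v^n)$, and the average of the others is at most $C(n,M)/|\Theta|$. So on trigonometric polynomials $R$ is a limit of averages of $Y$ and obeys the same estimates. They extend to $H^3$, because the series for each $R_\bm$ converges absolutely there. If $\|v\|_4\le M$, then replacing $v$ by $v^n$ changes $Y$ and $R$ by at most $C(M)/n$. It remains to take first $n$ and then $|\Theta|$ large.
\end{proof}

\begin{proposition}\label{p-av}
Let $\tw$ be a solution of \eqref{eff} which belongs to $C^1([0,T],H^s)$ for all $s$, and let $u_0=\tw(0)$. Then for large $|\Omega|$ the solution of \eqref{NS} is smooth on $[0,T]$, and
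\[
\sup_{0\le t\le T}\|\Phi_{-\Omega t}u(t)-\tw(t)\|_3\to0\quad\text{as}\quad|\Omega|\to\infty .
\]
\end{proposition}

\begin{proof}
The constants below do not depend on $\Omega$. Put
\[
F(t)=\int_0^t\big(Y(\tw(\tau),\Omega\tau)-R(\tw(\tau))\big)\,d\tau .
\]
Cut $[0,t]$ into intervals of length $|\Omega|^{-1/2}$ and a shorter remainder. On each full interval replace $\tw$ by its value at the left end and apply Lemma~\ref{l-av}. This gives
\[
\eta:=\sup_{t\le T}\|F(t)\|_0\le C|\Omega|^{-1/2}+T\varkappa(|\Omega|^{1/2})\to0 .
\]

Let $w=\Phi_{-\Omega t}u$ and $v=w-\tw$. Let $T'\le T$ be the largest time such that $\|v\|_3\le1$ on $[0,T']$. The Coriolis term is skew-symmetric in $H^4$, so the usual energy estimate $\frac d{dt}\|u\|_4\le C\|u\|_3\|u\|_4$ holds. Hence $\|v\|_4\le C$ on $[0,T']$, and by \eqref{inter} also $\|\dot v\|_0\le C$. The fields are divergence-free, so
\[
\langle Y(w,\theta)-Y(\tw,\theta),v\rangle\le\|\nabla\Phi_\theta\tw\|_{L^\infty}\|v\|_0^2\le C\|v\|_0^2 .
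\]
Therefore $\frac d{dt}\|v\|_0^2\le C\|v\|_0^2+2\langle\dot F,v\rangle$. Integrating the last term by parts we get
\[
\|v(t)\|_0^2\le C\eta+C\int_0^t\|v\|_0^2\,d\tau,\qquad t\le T'.
\]
By Gronwall's lemma and interpolation, $\|v\|_3\le C\eta^{1/8}$ on $[0,T']$. So $T'=T$ for large $|\Omega|$, and the assertion follows.
\end{proof}

\section{The effective equation}\label{s-eff}

\noindent{\it One triad.\/}
Three modes form a \emph{resonant triad}, written $\bm=\bk+\bl$, if $m=k+l$ and $\omega_\bm=\omega_\bk+\omega_\bl$.

\begin{lemma}\label{l-triad}
Let $\bm=\bk+\bl$ be a resonant triad with $\omega_\bm\ne0$ and $k\times l\ne0$. Put $G=(\mu_\bk-\mu_\bl)\Gamma_{\bk\bl\bm}$. Then the triad contributes to $R_\bm$, $R_\bk$ and $R_\bl$, respectively, the terms
\[
-G\,w_\bk w_\bl,\qquad
\frac{\omega_\bk}{\omega_\bm}\,\bar G\,w_\bm\bar w_\bl,\qquad
\frac{\omega_\bl}{\omega_\bm}\,\bar G\,w_\bm\bar w_\bk .
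\]
Moreover,
\begin{equation}\label{G}
|G|=\frac{|\mu_\bk-\mu_\bl|\;|\mu_\bk+\mu_\bl+\mu_\bm|\;|k\times l|}{2^{3/2}\,|k|\,|l|\,|m|}\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_{\bk\bl\bm}$. By \eqref{Y}, the pairs $\{\bk,\bl\}$, $\{\bm,\bar\bl\}$ and $\{\bm,\bar\bk\}$ enter $R_\bm$, $R_\bk$ and $R_\bl$ with the coefficients
\[
(\mu_\bl-\mu_\bk)\Gamma,\qquad(\mu_\bm-\mu_\bl)\bar\Gamma,\qquad(\mu_\bk-\mu_\bm)\bar\Gamma .
\]
The equality $m_3=k_3+l_3$ reads $\mu_\bm\omega_\bm=\mu_\bk\omega_\bk+\mu_\bl\omega_\bl$. Hence $\mu_\bm-\mu_\bl=(\mu_\bk-\mu_\bl)\omega_\bk/\omega_\bm$ and $\mu_\bk-\mu_\bm=(\mu_\bk-\mu_\bl)\omega_\bl/\omega_\bm$. This proves the first claim.

Let $n=k\times l/|k\times l|$. Up to a phase, $h_\bk=2^{-1/2}(n+i\mu_\bk^{-1}k\times n)$, and likewise for $\bl$ and $\bm$. Expanding the determinant we find
\[
|\Gamma|=2^{-3/2}|k\times l|\,\Big|\frac1{\mu_\bk\mu_\bl}+\frac1{\mu_\bk\mu_\bm}+\frac1{\mu_\bl\mu_\bm}\Big|,
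\]
which gives \eqref{G}.
\end{proof}

\noindent{\it The torus.\/}
For $\xi\in[0.4225,\,0.424]$ put
\[
\beta=\frac\xi2,\qquad\gamma=1-\frac\xi2,\qquad p=\frac1\xi,\qquad q=\frac3{2-\xi},\qquad S=p+q,\qquad d=p-q .
\]
On this interval $2.35<p<2.37$, $1.90<q<1.91$, $0<p^2-q^2<2$ and $\beta\gamma>0.16$. So the numbers
\[
\lambda_1=\frac{2+p^2-q^2}4,\qquad\lambda_2=\frac{p^2+q^2}2-\frac54,\qquad\lambda_3=\frac{2-p^2+q^2}4
\]
are positive. We take any $N_1,N_2,N_3\in\mathbb N$ and set
\begin{equation}\label{periods}
L_i=2N_i/\sqrt{\lambda_i}\,,\qquad i=1,2,3 .
\end{equation}
Then the vector $[n_1,n_2,n_3]:=(n_1\sqrt{\lambda_1},n_2\sqrt{\lambda_2},n_3\sqrt{\lambda_3})$ is a wave vector whenever the numbers $2n_i$ are integers, not all zero. Its squared length is
\begin{equation}\label{length}
\alpha_1p^2+\alpha_2q^2+\alpha_3,\qquad
\alpha_{1,2}=\frac{n_2^2}2\pm\frac{n_1^2-n_3^2}4,\qquad
\alpha_3=\frac{n_1^2+n_3^2}2-\frac{5n_2^2}4 .
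\end{equation}

For $j\ge0$, $\sigma=\pm1$ and $\sigma_j=(-1)^j\sigma$ we define three modes:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{mode}&k&\mu&\omega/\sqrt{\lambda_3}\\ \hline
A_j^\sigma&2^j[\sigma,\,0,\,\sigma_j]&2^j\sigma_j&1\\
B_j^\sigma&2^j[\tfrac32\sigma,\,1,\,-\tfrac12\sigma_j]&-2^j\sigma_jp&\beta\\
C_j^\sigma&2^j[-\tfrac12\sigma,\,-1,\,\tfrac32\sigma_j]&2^j\sigma_jq&\gamma
\end{array}
\]
The equalities $|\mu|=|k|$ follow from \eqref{length}. Since $\beta+\gamma=1$, there are two families of resonant triads,
\begin{equation}\label{triads}
\text{(I)}\quad A_j^\sigma=B_j^\sigma+C_j^\sigma,\qquad\qquad
\text{(II)}\quad A_{j+1}^\sigma=B_j^\sigma+C_j^{-\sigma}.
\end{equation}
In (I) the curl eigenvalues of $A,B,C$ are $2^j\sigma_j(1,-p,q)$, and in (II) they are $-2^j\sigma_j(2,p,q)$. By \eqref{G} and Heron's formula, $|G|=2^jg$ in (I) and $|G|=2^jg\rho$ in (II), where
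\[
g=\frac{S(1-d)\sqrt{(S^2-1)(1-d^2)}}{2^{5/2}pq},\qquad
\rho=\frac{d\,(S+2)\sqrt{(S^2-4)(4-d^2)}}{2S(1-d)\sqrt{(S^2-1)(1-d^2)}}\,.
\]
Substituting $S=2(1+\xi)/(\xi(2-\xi))$ and $d=2(1-2\xi)/(\xi(2-\xi))$ we get
\begin{equation}\label{rho}
\rho^2=16\,P_1(\xi)/P_2(\xi),
\end{equation}
where
\begin{align*}
P_1(\xi)&=(1-\xi+\xi^2)(1+3\xi-\xi^2)^3(-1+4\xi-\xi^2)(1-\xi)(1-2\xi)^2,\\
P_2(\xi)&=(2+\xi^2)(2+4\xi-\xi^2)(2-2\xi-\xi^2)(-2+6\xi-\xi^2)^3(1+\xi).
\end{align*}
This gives $\rho^2>1.62$ at $\xi=0.4225$ and $\rho^2<1.49$ at $\xi=0.424$, while $2^{2/3}=1.587\ldots$ From now on we fix a number $\xi$ in this interval for which
\begin{equation}\label{K41}
\rho=r:=2^{1/3}.
\end{equation}
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{l-degree}
The number $\xi$ is not a root of a non-zero rational polynomial of degree at most $6$.
\end{lemma}

\noindent{\it The invariant chain.\/}
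Let $\mathcal S$ be the set of all modes $A_j^\sigma,B_j^\sigma,C_j^\sigma$ and their conjugates.

\begin{lemma}\label{l-closed}
Let $\bm=\bk+\bl$ be a resonant triad with $\bk,\bl\in\mathcal S$ and $\mu_\bk\ne\mu_\bl$. Then $\bm\in\mathcal S$. Up to conjugation and to moving terms across the equality sign, the triad is one of \eqref{triads}.
\end{lemma}

\begin{proof}
If $\omega_\bm=0$, then $k_3=-l_3\ne0$ and $\omega_\bk=-\omega_\bl$. So $\mu_\bk=\mu_\bl$, which is excluded. Conjugating if necessary, we may assume that $\omega_\bm=f\sqrt{\lambda_3}$ with $f>0$. Then $f$ is one of the numbers
\[
1=\beta+\gamma,\quad \beta=1-\gamma,\quad \gamma=1-\beta,\quad 2,\quad 2\beta,\quad 2\gamma,\quad 1+\beta,\quad 1+\gamma,\quad \gamma-\beta ,
\]
which we regard as polynomials in $\xi$ of degree at most one. Write $m=[n_1,n_2,n_3]$. The $n_i$ are rational and $n_3\ne0$. By \eqref{length},
\begin{equation}\label{identity}
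n_3^2=f^2\Big(\frac{\alpha_1}{\xi^2}+\frac{9\alpha_2}{(2-\xi)^2}+\alpha_3\Big).
\end{equation}
After clearing the denominators this is a rational polynomial relation of degree at most $6$. By Lemma~\ref{l-degree} it holds identically in $\xi$. So $f$ can vanish only at $\xi=0$ or $\xi=2$, which excludes the last three values in the list. Three cases remain.

\emph{a) $f$ is constant.} Then $\alpha_1=\alpha_2=0$, that is $n_2=0$ and $|n_1|=|n_3|$. So \eqref{identity} gives $f=1$, and $\{\bk,\bl\}=\{B_i^\sigma,C_j^{\sigma'}\}$. Since $n_2=2^i-2^j=0$, we have $i=j$. This is (I) if $\sigma'=\sigma$ and (II) otherwise.

\emph{b) $f$ is a multiple of $2-\xi$.} Then $\alpha_1=\alpha_3=0$, so $|n_1|=\frac12|n_2|$, $|n_3|=\frac32|n_2|$ and $f=\gamma$. Hence the pair consists of some $A_i^\sigma$ and the conjugate of some $B_j^{\sigma'}$. Now $|n_2|=2^j$, so $|2^i\sigma-3\cdot2^{j-1}\sigma'|=2^{j-1}$. Thus $\sigma'=\sigma$ and $i\in\{j,j+1\}$, which gives (I) or (II).

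\emph{c) $f$ is a multiple of $\xi$.} Then $\alpha_2=\alpha_3=0$, so $|n_1|=\frac32|n_2|$, $|n_3|=\frac12|n_2|$ and $f=\beta$. The pair consists of some $A_i^\sigma$ and the conjugate of some $C_j^{\sigma'}$, and $|2^i\sigma+2^{j-1}\sigma'|=3\cdot2^{j-1}$. Thus either $\sigma'=\sigma$ and $i=j$, which is (I), or $\sigma'=-\sigma$ and $i=j+1$, which is (II).

In each case $\mu_\bm$ is determined by $m$ and the condition $\omega_\bm>0$, so $\bm\in\mathcal S$.
\end{proof}

We now fix the phases of the vectors $h_\bk$, by induction on $j$. The phases for $A_0^\pm$ and for all $B_j^\pm$ are arbitrary. Once those for $A_j^\pm$ are known, we choose the phases for $C_j^\pm$ so that $G=2^jg$ in both triads (I). Then we choose the phases for $A_{j+1}^\pm$ so that $G=-2^jgr$ in both triads (II).

Given real sequences $(a_j),(b_j),(c_j)$, consider the field $\tw$ whose coefficient is $a_j$ at $A_j^\pm$, $b_j$ at $B_j^\pm$, $c_j$ at $C_j^\pm$, the same at the conjugate modes, and zero outside $\mathcal S$. By Lemmas \ref{l-triad} and \ref{l-closed}, a smooth curve of such fields solves \eqref{eff} if and only if
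\begin{equation}\label{chain}
\begin{aligned}
\dot a_j&=2^{j-1}gr\,b_{j-1}c_{j-1}-2^jg\,b_jc_j-\nu4^ja_j,\\
\dot b_j&=2^jg\beta\,(a_j-ra_{j+1})\,c_j-\nu4^jp^2b_j,\\
\dot c_j&=2^jg\gamma\,(a_j-ra_{j+1})\,b_j-\nu4^jq^2c_j
\end{aligned}
\end{equation}
for all $j\ge0$, where $b_{-1}=c_{-1}=0$. We fix $\delta\in(0,\frac12]$ and take the initial data
\begin{equation}\label{data}
\begin{gathered}
a_0(0)=1,\qquad a_j(0)=0\quad(j\ge1),\\
b_j(0)=\sqrt\beta\,\delta_j,\qquad c_j(0)=\sqrt\gamma\,\delta_j,\qquad \delta_j=\delta e^{-j^2}.
\end{gathered}
\end{equation}
They define a $C^\infty$-smooth field $u_0$, independent of $\nu$.

\begin{lemma}\label{l-global}
For each $\nu>0$ the problem \eqref{chain}, \eqref{data} has a solution such that $\tw\in C^1([0,\infty),H^s)$ for all $s$. It satisfies
\begin{equation}\label{energy}
\sum_j(a_j^2+b_j^2+c_j^2)(t)+2\nu\int_0^t\sum_j4^j(a_j^2+p^2b_j^2+q^2c_j^2)\,d\tau\le2 .
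\end{equation}
\end{lemma}

\begin{proof}
Replace $\delta_j$ by zero for $j\ge n$. Then $b_j=c_j=a_{j+1}=0$ for $j\ge n$, and \eqref{chain} is a finite system. Since $\beta+\gamma=1$, the cubic terms cancel in the derivative of $\sum(a_j^2+b_j^2+c_j^2)$. This gives \eqref{energy} and global existence. Put $E_s=\sum4^{sj}(a_j^2+b_j^2+c_j^2)$ for $s\ge0$. Since $|a_j|\le\sqrt2$,
\[
\dot E_s+2\nu E_{s+1}\le C_s\sum_j4^{sj}2^j|b_jc_j|\le C_s(E_sE_{s+1})^{1/2}.
\]
So every $E_s$ is bounded on bounded time intervals, uniformly in $n$. By the Arzel\`a--Ascoli theorem a subsequence converges, as $n\to\infty$, to a solution with the required properties.
\end{proof}

\section{Dissipation in the chain}\label{s-diss}

Let $\kappa=g\sqrt{\beta\gamma}$ and
\[
\Lambda=\frac1\kappa\sum_{j\ge0}r^{-2j}\log\frac2{\delta_j}<\infty,\qquad T=12\Lambda,\qquad\nu_0=\frac\kappa{48}\,.
\]
For the solution from Lemma~\ref{l-global} we introduce the dissipation in the $j$-th link,
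\[
\cD_j=\nu4^j\int_0^T(a_j^2+p^2b_j^2+q^2c_j^2)\,dt .
\]
By \eqref{energy}, $\cD_j\le1$. For $0<\nu\le\nu_0$ let $J\ge0$ be the largest integer such that
\[
\eps:=\nu r^{4J}\le\nu_0 .
\]
As $r^4<3$, we have $\nu_0/3<\eps\le\nu_0$. Note also that $2^J=(\eps/\nu)^{3/4}$ and $\sum_{j\ge0}r^{-2j}<3$.

\begin{proposition}\label{p-diss}
There are $n\in\mathbb N$ and $c_0>0$, independent of $\nu\in(0,\nu_0]$, such that $\cD_j\ge c_0$ for some $j\ge0$ with $J-n<j\le J$.
\end{proposition}

The proof is guided by a mechanical picture. Put
\[
z_j(t)=r^j\int_0^ta_j(\tau)\,d\tau .
\]
For $\nu=0$ these are the displacements of particles with masses $r^{-2j}$, which repel their neighbours exponentially, as in the Toda lattice \cite{Toda}. The chain has positive momentum and can be compressed only by a finite amount. So either it loses momentum, or its $J$-th particle moves far. We show that both alternatives require dissipation.

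\begin{proof}
\emph{Step 1: the compression is bounded.} For a fixed $j$ put
\[
y_\pm=\frac12\Big(\frac{c_j}{\sqrt\gamma}\pm\frac{b_j}{\sqrt\beta}\Big),\qquad
H=2^j\kappa\,(a_j-ra_{j+1}),\qquad
\nu_\pm=\nu4^j\,\frac{p^2\pm q^2}2\,.
\]
Then $0<\nu_-<\nu_+\le5\nu4^j$, and by \eqref{chain}
\[
\dot y_+=(H-\nu_+)y_++\nu_-y_-,\qquad
\dot y_-=(-H-\nu_+)y_-+\nu_-y_+ .
\]
The off-diagonal coefficients are positive, $y_+(0)=\delta_j$ and $y_-(0)=0$. Hence $y_\pm\ge0$ for all $t\ge0$, and
\[
y_+(T)\ge\delta_j\exp\Big(\int_0^TH\,dt-5\nu4^jT\Big).
\]
On the other hand $y_+^2\le(b_j^2+c_j^2)/(4\beta\gamma)<4$ by \eqref{energy}. Since $2=r^3$, we have $\int_0^TH\,dt=\kappa r^{2j}(z_j(T)-z_{j+1}(T))$. Therefore
\[
z_j(T)-z_{j+1}(T)\le\frac1\kappa\Big(r^{-2j}\log\frac2{\delta_j}+5\nu r^{4j}T\Big).
\]
Summing these inequalities and using that $5/(r^4-1)<4$, we get
\begin{equation}\label{step1}
z_j(T)\le z_J(T)+\Lambda+4\eps T/\kappa,\qquad0\le j\le J .
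\end{equation}

\emph{Step 2: the last particle.} By the Cauchy--Schwarz inequality, for every $j$
\begin{equation}\label{CS}
\int_0^T|a_j|\,dt\le\Big(\frac{T\cD_j}{\nu4^j}\Big)^{1/2}.
\end{equation}
As $\nu4^J=\eps r^{2J}$, this yields
\begin{equation}\label{step2}
|z_J(T)|\le(T\cD_J/\eps)^{1/2}.
\end{equation}

\emph{Step 3: the momentum.} Let $M=\sum_{j\le J}r^{-j}a_j$, so that $M(0)=1$. In the derivative of $M$ the quadratic terms telescope:
\[
\dot M=-g\,r^{2J}b_Jc_J-\nu\sum_{j\le J}r^{-j}4^ja_j .
\]
Since $r^{2J}=\nu4^J/\eps$, the integral over $[0,T]$ of the modulus of the first term is at most $g\cD_J/\eps$. By \eqref{CS}, the same integral for the $j$-th term of the sum is at most
\[
(\nu r^{4j}T\cD_j)^{1/2}=r^{-2(J-j)}(\eps T\cD_j)^{1/2}.
\]
Thus for $0\le t\le T$
\begin{equation}\label{step3}
M(t)\ge1-\frac{g\cD_J}\eps-(\eps T)^{1/2}\sum_{j\le J}r^{-2(J-j)}\cD_j^{1/2}.
\end{equation}

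\emph{Step 4: conclusion.} By \eqref{step1}, \eqref{step2} and the choice of $T$ and $\nu_0$,
\[
\frac1T\int_0^TM\,dt=\frac1T\sum_{j\le J}r^{-2j}z_j(T)
\le3\Big(\frac{\cD_J}{\eps T}\Big)^{1/2}+\frac{3\Lambda}T+\frac{12\eps}\kappa
\le3\Big(\frac{\cD_J}{\eps T}\Big)^{1/2}+\frac12\,.
\]
Together with \eqref{step3} this gives
\[
\frac12\le\frac{g\cD_J}\eps+3\Big(\frac{\cD_J}{\eps T}\Big)^{1/2}+(\eps T)^{1/2}\sum_{j\le J}r^{-2(J-j)}\cD_j^{1/2}.
\]
Choose $n\ge1$ with $3(\nu_0T)^{1/2}r^{-2n}\le\frac14$. Since $\cD_j\le1$, the terms with $j\le J-n$ contribute at most $\frac14$. Let $\cD_*$ be the largest of the remaining $\cD_j$. Then
\[
\frac14\le\frac{3g\cD_*}{\nu_0}+3\Big(\frac{3\cD_*}{\nu_0T}\Big)^{1/2}+3(\nu_0T\cD_*)^{1/2}.
\]
This inequality does not contain $\nu$, and it bounds $\cD_*$ from below by a positive constant.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let first the periods be given by \eqref{periods} and \eqref{K41}. Take $u_0$ from \eqref{data}, and take $T$ and $\nu_0$ from Section~\ref{s-diss}. Fix $\nu\le\nu_0$, and let $\tw$ be the smooth solution of \eqref{eff} given by Lemma~\ref{l-global}.

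Let $j$ be the index from Proposition~\ref{p-diss}. The modes $A_j^\pm,B_j^\pm,C_j^\pm$ have wave numbers between $2^{J-n}$ and $3\cdot2^J$, and $2^J=(\eps/\nu)^{3/4}$ with $\nu_0/3<\eps\le\nu_0$. So they lie in the range of $\Pi_\nu$ if $C$ is a large constant, independent of $\nu$. Each of the amplitudes $a_j,b_j,c_j$ is carried by four modes. Hence
\[
\nu\int_0^T\|\Pi_\nu\tw\|_1^2\,dt\ge4\cD_j\ge4c_0 .
\]
The isometries $\Phi_\theta$ commute with $\Pi_\nu$. By Proposition~\ref{p-av}, for large $|\Omega|$ the solution $u$ is smooth on $[0,T]$, and
\[
\nu\int_0^T\|\Pi_\nu u\|_1^2\,dt\ \to\ \nu\int_0^T\|\Pi_\nu\tw\|_1^2\,dt
\quad\text{as}\quad|\Omega|\to\infty .
\]
So \eqref{anomaly} holds with $c=c_0$ once $|\Omega|\ge\Omega_0(\nu)$.

Finally, if $u$ solves \eqref{NS}, then for any $h>0$ the field $h\,u(t,x/h)$ solves the same equation with the periods $hL_i$ and the viscosity $h^2\nu$. Thus the assertion holds, with other constants, for all the triples
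\[
2h\big(N_1/\sqrt{\lambda_1},\ N_2/\sqrt{\lambda_2},\ N_3/\sqrt{\lambda_3}\big),\qquad h>0,\quad N_i\in\mathbb N .
\]
They are dense in $(0,\infty)^3$. \qed

\appendix
\section{Proof of Lemma \ref{l-degree}}\label{app}

Let $K=\Q(r)$. We use the standard fact that its ring of integers is $\Z[r]$ and is a principal ideal domain. By \eqref{rho} and \eqref{K41}, $\xi$ is a root of the polynomial
\[
P=P_2-r^{10}P_1\in\Z[r][x].
\]
It has degree $13$, leading coefficient $r^{16}-1$ and constant term $-r^{10}(r^8-1)$.

Fix an extension $v$ of the $2$-adic valuation to all algebraic numbers, with $v(2)=1$. Since $P\equiv x^{12}(1+x)$ modulo $r$, exactly one root of $P$ has valuation zero, and the other twelve have positive valuation. Let $x$ be one of these twelve. Then $v(P_1(x))=0$, so $v(P_2(x))=10/3$. If $v(x)\ge1/2$, then $v(P_2(x))\ge6$, which is impossible. Hence $v(x)<1/2$, $v(P_2(x))=12v(x)$ and $v(x)=5/18$. Such a number has degree at least $18$ over $\Q$.

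If $\xi\notin K$, then $\xi$ has at least two conjugates over $K$. They are roots of $P$, so one of them has valuation $5/18$, and the degree of $\xi$ is at least $18$. It remains to exclude the case $\xi\in K$.

Suppose that $\xi\in K$. Then $v(\xi)\in\frac13\Z$, so $v(\xi)=0$. The quadratic factors of $P_2(\xi)$ have valuation zero, whence
\[
v(1+\xi)=10/3+v(P_1(\xi))\ge10/3 .
\]
It follows that both factors
\[
1-\xi=2-(1+\xi),\qquad-1+4\xi-\xi^2=-6+6(1+\xi)-(1+\xi)^2
\]
of $P_1(\xi)$ have valuation one. Therefore $v(1+\xi)\ge16/3$.

Write $\xi=y/z$ with coprime $y,z\in\Z[r]$. Then $z$ divides $r^{16}-1$. Next, $y$ divides $r^{10}(r^8-1)$ and is prime to $r$, so it divides $r^8-1$. Finally, $r^{16}$ divides $y+z$. For $x\in K$ let $N(x)=|x|\,|x'|^2$ be the modulus of its norm, where $x'$ is a complex conjugate of $x$. We have obtained that
\[
N(y)\mid255,\qquad N(z)\mid65535,\qquad N(y+z)=2^{16}m,\quad m\in\mathbb N .
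\]
Since $|y|=\xi|z|$ and $|y+z|=(1+\xi)|z|$, the inequality $\big||y'+z'|-|z'|\big|\le|y'|$, multiplied by $|z|^{1/2}$, reads
\begin{equation}\label{norms}
\Big|\frac{256\sqrt m}{\sqrt{1+\xi}}-\sqrt{N(z)}\Big|\le\sqrt{N(y)/\xi}\,.
\end{equation}
Here $214<256/\sqrt{1+\xi}<215$.

If $N(z)\ne65535$, then $N(z)\le21845$ and $\sqrt{N(z)}<148$. The left-hand side of \eqref{norms} then exceeds $66$, while the right-hand side is less than $25$.

If $N(z)=65535$, then $z$ is an associate of $r^{16}-1$. So $y$ divides $z$ and must be a unit, and the right-hand side of \eqref{norms} is less than $2$. But $255<\sqrt{N(z)}<256$, whereas the first term in \eqref{norms} is less than $215$ for $m=1$ and greater than $302$ for $m\ge2$.

Both cases are contradictory, so $\xi\notin K$. \qed

\end{document}
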